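\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem*{remark}{Remark}
\makeatletter\let\c@equation=\c@subsection\makeatother
\renewcommand{\theequation}{\thesubsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
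\renewcommand{\o}{\otimes}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Hodge numbers in the semi-classical limit]
{The Hodge numbers of moduli spaces of curves in the semi-classical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Getzler's formula for the Hodge polynomial of $\Mbar_{1,n}$ is a sum over
graphs, whose input in genus $1$ is the cohomology of local systems on
$\CM_{1,1}$ \cite{Getzler}. The answer is assembled from Tate Hodge
structures and those of cusp forms, which have just two non-zero Hodge
numbers, as far apart as the weight allows. In this paper, we ask what the
corresponding building blocks look like in higher genus.

Let $\HH$ be the local system on $\CM_g$ with fibre $H^1(C,\Q)$, and let
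$\VV_\lambda\subset\HH^{\o|\lambda|}$ be the symplectic local system of
highest weight $\lambda_1\ge\dots\ge\lambda_g\ge0$. On the moduli space
$\CA_g$ of abelian varieties, the Hodge filtration on the cohomology of
$\VV_\lambda$ has at most $2^g$ steps, however large $\lambda$ may be
\cite[Ch.~VI]{FC}. Siegel modular forms describe the cohomology of
$\VV_\lambda$ on $\CM_2$ \cite{Petersen}, and on $\CM_3$ when $|\lambda|$
is even \cite{BFG,Taibi}. The new motives found in genus $3$ for odd
$|\lambda|$ have equally sparse Hodge numbers \cite{CFG}. In higher genus,
recent work concerns small cohomological degree (see the survey
\cite{Payne}) and the distribution of the total Hodge numbers \cite{CK}.

We show that the sparse pattern does not persist. For $g\ge4$, the Hodge
types in the Euler characteristic of $\VV_\lambda$ spread out, as
$\lambda\to\infty$, according to a piecewise polynomial density given by
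Hodge integrals (Theorem \ref{law}). This might still be a superposition
of many sparse pieces. Our main result, Theorem \ref{main}, rules this out
for $g\ge11$, by bounding from below the individual Hodge numbers of
\emph{every} Galois subrepresentation. It has the following consequence.

\begin{theorem*}
Let $g\ge11$ and $0<\delta<1/2g$, and put $w=3g-3+n$. For all large $n$,
the motive $H^w(\Mbar_{g,n})$ has an absolutely simple summand $S$ such
that $h^{w,0}(S)\ne0$ and
$$
h^{w-k,k}(S)\ne0 \quad\text{for every integer $k$ with }
\delta n\le k\le(1/g-\delta)n .
$$
In any decomposition into simple motives, the summands of this kind account
for all but an exponentially small fraction of $h^{w,0}(\Mbar_{g,n})$.
\end{theorem*}

The proof reduces modulo a prime $p$ comparable to the weight. By the
theory of Fontaine and Laffaille, a gap in the Hodge numbers forces certain
differential forms to be exact. The transcendence of the period map over
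$\C$ then produces one of these forms with a non-zero coefficient of
$(t_1\cdots t_{3g-3})^{p-1}$, which is impossible.

We do not obtain a closed formula for the Hodge numbers, and our main
result does not cover $g\le10$. Throughout, we write
$$
d=3g-3 , \qquad c=\dim\CA_g-d=\tfrac12(g-2)(g-3) , \qquad w=d+|\lambda| ,
$$
and $E$ denotes the Hodge bundle.

\section{Weyl's character formula and the semi-classical limit}

Fix integers $\mu_1>\dots>\mu_g>0$, and let $\lambda=r\mu$. We record the
Hodge polynomial of $H^\bullet(\CM_g,\VV_\lambda)$ as a signed measure on
the line:
$$
\nu_r = \frac{1}{\dim\VV_\lambda} \sum_{i,j} (-1)^i
\dim\gr_F^jH^i(\CM_g,\VV_\lambda) \, \delta_{(j-w/2)/r} .
$$
A finite cover of $\CM_g$ has the homotopy type of a finite complex, so
\begin{equation} \label{betti}
\dim H^\bullet(\CM_g,\VV_\lambda) \le C_g \dim\VV_\lambda .
\end{equation}
Thus the $\nu_r$ have bounded total variation, as well as bounded support.

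As in Heckman's work \cite{Heckman}, $1/r$ plays the part of Planck's
constant. The classical limit of the normalized character of
$\VV_\lambda$ is the entire function on $\C^g$
$$
\Theta(\xi) = C_\mu \frac{\sum_\sigma\operatorname{sgn}(\sigma)
e^{\pair{\sigma\mu}{\xi}}}
{\prod_{a<b}(\xi_a-\xi_b)\prod_{a\le b}(\xi_a+\xi_b)} ,
$$
where $\sigma$ runs over the Weyl group of $\Sp_{2g}$, and $C_\mu>0$ is
such that $\Theta(0)=1$.

\begin{theorem} \label{law}
Let $g\ge4$. As $r\to\infty$ with fixed parity, $\nu_r$ converges weakly to
a measure $\rho(u)\,du$, where $\rho$ is piecewise polynomial, with breaks
among the points $\frac12(\pm\mu_1\pm\dots\pm\mu_g)$. There is a constant
$\kappa>0$ such that
$$
\rho\bigl(\tfrac12|\mu|-u\bigr) \sim (-1)^d\kappa\,u^{c-1}
\quad\text{as $u\to0^+$.}
$$
In particular, the limit is non-zero and has no atoms.
\end{theorem}

\begin{proof}
Let $\mathcal V_\lambda$ be the canonical extension of $\VV_\lambda$ to
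$\Mbar_g$, and let $D$ be the boundary. Since the Hodge spectral sequence
of the logarithmic de Rham complex degenerates \cite{Saito},
$$
\sum_{i,j}(-1)^i\dim\gr_F^jH^i(\CM_g,\VV_\lambda)\,y^j =
\sum_{i,j}(-y)^iy^j\,
\chi\bigl(\Mbar_g,\Omega^i(\log D)\o\gr^j\mathcal V_\lambda\bigr) .
$$
We set $y=e^{s/r}$ and apply the Riemann--Roch theorem for stacks
\cite{Toen}. It states that
$\chi(\mathcal F)=\sum_Z\int_Z\ch_\gamma(\mathcal F)\,T_Z$, where $Z$ runs
over the components of the inertia stack, $\gamma$ is the tautological
automorphism on $Z$, and the class $T_Z$ is independent of $\mathcal F$.
For $Z=\Mbar_g$ it is the Todd class. All other components have dimension
less than $d$.

On $Z$, let $x_a$ and $\omega_i$ be the Chern roots of $E$ and
$\Omega^1(\log D)$, and let $\gamma_a$ and $\eta_i$ be the corresponding
eigenvalues of $\gamma$. With $\chi_\lambda$ the character of
$\VV_\lambda$, put
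$$
\Theta_{r,\gamma}(\xi)=\chi_\lambda\bigl(\gamma_1e^{\xi_1/r},\dots,
\gamma_ge^{\xi_g/r}\bigr)\big/\dim\VV_\lambda .
$$
Rescale cohomology classes of degree $2k$ by $r^{-k}$, and let $T_{Z,r}$ be
the rescaled class $T_Z$. The contribution of $Z$ to $\int e^{su}d\nu_r(u)$
becomes
$$
e^{-ds/2r}\,r^{\dim Z}\int_Z \Theta_{r,\gamma}\bigl(\tfrac s2+x\bigr)
\prod_{i=1}^d\bigl(1-\eta_ie^{(s+\omega_i)/r}\bigr)\,T_{Z,r} .
$$

The functions $\Theta_{r,\gamma}$ are locally bounded uniformly in $r$, so
their limits may be computed at generic $\xi$ by Weyl's formula. If
$\gamma$ acts on $E$ by $\pm1$, the limit is $(\pm1)^{|\lambda|}\Theta$.
Otherwise, fewer than $g^2$ factors of Weyl's denominator tend to zero,
while $\dim\VV_\lambda$ grows like $r^{g^2}$, and the limit is $0$.

At least $\dim Z$ of the $\eta_i$ equal $1$, because each orbit of $\gamma$
on the branches of $D$ gives one invariant logarithmic form, and at most
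one invariant normal direction. Hence $\int e^{su}d\nu_r(u)$ converges to a
linear combination of the integrals
\begin{equation} \label{limit}
\int_Z\Theta\bigl(\tfrac s2+x\bigr)\prod_{\eta_i=1}(s+\omega_i) ,
\end{equation}
taken over components for which the product has exactly $\dim Z$ factors.
The component $\Mbar_g$ has coefficient $(-1)^d$. In particular, $\nu_r$
converges weakly.

Grouping the elements of the Weyl group by their signs
$\epsilon\in\{\pm1\}^g$, we find
$$
\Theta\bigl(\tfrac s2+x\bigr) = C_\mu \sum_\epsilon
\frac{\epsilon_1\cdots\epsilon_g\,e^{s\pair{\epsilon}{\mu}/2}}
{\prod_{a\le b}(s+x_a+x_b)} \cdot
\frac{\det(e^{\epsilon_a\mu_ax_b})}{\prod_{a<b}(x_a-x_b)} .
$$
Thus \eqref{limit} is a combination of the functions $e^{sb}s^{-k}$, where
$b=\pair{\epsilon}{\mu}/2$ and $k\ge c+d-\dim Z\ge1$. Since
$$
e^{sb}s^{-k}=\int_{-\infty}^be^{su}\frac{(b-u)^{k-1}}{(k-1)!}\,du
\qquad(\operatorname{Re}s>0),
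$$
the limit has a density of the required form.

The term $e^{s|\mu|/2}s^{-c}$ arises only from $Z=\Mbar_g$. Its coefficient
is $(-1)^dC_\mu\int e^{c_1(L_\mu)}$, where $L_\mu$ is the line bundle of
weight $\mu$ on the flag bundle of $E$. Now $E$ is nef and $\det E$ is big,
and $L_\mu$ is the product of $\det E$ with a nef and relatively ample line
bundle. The integral is therefore positive.
\end{proof}

\section{Jets of the period map}

On a fixed affine variety, polynomials of degree $k$ generate jets of order
at most a constant times $k$. In this section, we show that polynomials in
the periods of curves do arbitrarily better, both over $\C$ and in large
characteristic. The first lemma adapts the differentiation argument of Ein,
K\"uchle and Lazarsfeld \cite{EKL} to transcendental functions.

\begin{lemma} \label{jets}
Let $\beta=(\beta_i)$ be a finite family of holomorphic functions on a ball
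$Y\subset\C^d$, and let $W_k\subset\CO(Y)$ be the space of polynomials in
$\beta$ of degree at most $k$. Suppose that, for every $x$ outside a
countable union of proper analytic subsets, and every smooth germ $Z$ at
$x$ of positive dimension,
\begin{equation} \label{trdeg}
\operatorname{trdeg}_\C\C(\beta|_Z)>\dim Z .
\end{equation}
Then for every integer $A\ge1$, there are $k\ge1$ and $y\in Y$ such that
the map $W_k\to\CO_y/\m_y^{Ak+1}$ is surjective.
\end{lemma}

\begin{proof}
Let $W_k(r)_y=W_k\cap\m_y^r$. Away from a proper analytic subset of $Y$,
these spaces form a holomorphic vector bundle $W_k(r)$. We regard its local
sections as functions $F(y,x)$ which vanish to order $r$ on the diagonal
$\Delta$. If $F$ is such a section, then $\p_y^\alpha F$ is a section of
$W_k(r-|\alpha|)$.

Call a point \emph{general} if all of these bundles are defined there,
\eqref{trdeg} holds there, and $\beta$ is an immersion there. The last
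condition is generically true, by \eqref{trdeg} applied to the fibres of
$\beta$. So only countably many proper analytic subsets are excluded.

Put $a=A+1$, let $I_k\supset\Delta$ be the common zero set of the sections
of $W_k(ak)$, and fix a general point $y_0$. Taking powers shows that
$I_{kl}\subset I_k$. Hence there is a $k_0$ such that the germ of
$I=I_{k_0}$ at $(y_0,y_0)$ lies in every $I_k$. We claim that $\Delta$ is
an irreducible component of this germ.

If not, $\Delta$ lies in a component $I'$ of dimension $d+z$, with $z>0$.
By analytic continuation, the sections of every $W_k(ak)$ vanish on an
irreducible representative of $I'$, wherever they are defined. Both
projections $I'\to Y$ have generic rank $d$, since $I'\supset\Delta$.
Choose a smooth point $(y,x)$ of $I$, lying on $I'$, at which both are
submersions, and such that $y$ and $x$ are general. The fibre of $I'$ over
$y$ is a smooth germ $Z$ at $x$, of dimension $z$.

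Let $(R,\mathfrak p)$ be the localization of $\CO_x$ at the ideal of $Z$.
Since $Z$ is the zero set of $W_{k_0}(ak_0)_y$ near $x$, this space
contains a system of parameters $h=(h_1,\dots,h_{d-z})$ of $R$. Choose
$e\ge1$ such that $\mathfrak p^e\subset(h)$.

If $F$ is a section of $W_k((a+e)k)$ near $y$, then $\p_y^\alpha F$
vanishes on $I'$ for $|\alpha|\le ek$. The vector fields $\p/\p y_i$ span
the normal space of $I'$, because the second projection is a submersion.
Hence $F$ vanishes to order at least $ek$ along $I'$, and
$$
W_k((a+e)k)_y\subset\mathfrak p^{ek}\subset(h)^k .
$$
It follows that the image of $W_k$ in $R/(h)^k$ has dimension $O(k^d)$.

On the other hand, take $k=2jk_0$. By \eqref{trdeg}, there are at least
$\binom{j+z+1}{z+1}$ elements $Q_l\in W_{jk_0}$ which are linearly
independent on $Z$. As $h$ is a regular sequence, the elements
$Q_lh^\alpha\in W_k$ with $|\alpha|\le j$ are linearly independent modulo
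$(h)^k$. Their number grows like $k^{d+1}$. This contradiction proves the
claim.

We may therefore choose a general $y$ such that $W_{k_0}(ak_0)_y$ generates
an $\m_y$-primary ideal $\mathfrak a\subset\m_y^{ak_0}$. Since $\beta$ is
an immersion at $y$, we have $\CO_y=W_l+\mathfrak a$ for some $l$. By
induction, $\CO_y=W_{l+jk_0}+\mathfrak a^j$ for all $j$, and we may take
$k=l+jk_0$ with $j$ large.
\end{proof}

To verify \eqref{trdeg}, we use the Ax--Schanuel theorem of Mok, Pila and
Tsimerman \cite[Theorem 1.1]{MPT}. We view the Siegel space as an open
subset of the Lagrangian Grassmannian $\LG$.

\begin{theorem} \label{AS}
Let $W\subset\LG\times\CA_g$ be an algebraic subvariety, and let $Z$ be an
irreducible analytic germ contained both in $W$ and in the graph of the
uniformization of $\CA_g$. If $\dim W<\dim Z+\dim\CA_g$, then the image of
$Z$ lies in a proper weakly special subvariety of $\CA_g$.
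\end{theorem}

We now fix some notation for the rest of the paper. Let $X$ be a smooth
projective scheme over $\Q$ with a map to $\Mbar_g$, such that the preimage
$X^\circ$ of $\CM_g$ is a finite \'etale cover, and its complement $D$ is a
simple normal crossings divisor. Let $H\supset E$ be the canonical
extension to $X$ of the relative de Rham cohomology, with its connection
$\nabla$ and its pairing. The pairing induces pairings on tensor and
exterior powers.

Let $U\subset X^\circ$ be a dense affine open set with \'etale coordinates
$t_1,\dots,t_d$ and a symplectic basis $e_1,\dots,e_g,f_1,\dots,f_g$ of
$H$, where the $e_a$ span $E$. Put $\ell=e_1\wedge\dots\wedge e_g$. We
spread these data out over a ring $\Z[1/N]$, so that $(X,D)$ has good
reduction and $U$ is dense in every fibre. All primes below are supposed
not to divide $N$.

\begin{definition}
A tuple $(s_0,\dots,s_{d+1})$ of vectors in $\Lambda^gH_x$ is
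\emph{admissible} if $\pair{\ell}{s_0}\ne0$, and the $d+1$ rational
functions $\pair{\,\cdot\,}{s_i}/\pair{\,\cdot\,}{s_0}$ on $\LG(H_x)$ have
independent differentials at the point $E_x$. We then write
$\beta_i=\pair{\ell}{s_i}/\pair{\ell}{s_0}$.
\end{definition}

\begin{proposition} \label{socle}
Let $\eps>0$, and let $p$ be a prime which is sufficiently large in terms
of $g$ and $\eps$. Let $s_0,\dots,s_{d+1}$ be horizontal sections of
$\Lambda^gH$, admissible at every point of a non-empty connected open set
$U'\subset U\o\Fbar_p$. For a general closed point $x\in U'$, there is a
polynomial $Q$ over $\Fbar_p$, of degree at most $\eps p$, such that
$$
Q(\beta)=\prod_{i=1}^d\bigl(t_i-t_i(x)\bigr)^{p-1}
+\text{terms of higher order at $x$} .
$$
\end{proposition}

\begin{proof}
Fix an integer $A\ge2d/\eps$. We first work over $\C$, with an admissible
tuple of horizontal sections on a small ball $Y\subset U(\C)$. Then
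$\beta=\pi\circ\tau$, where $\tau:Y\to\LG$ is the period map, and $\pi$ is
a rational map from $\LG$ to $\C^{d+1}$, smooth along $\tau(Y)$.

Let $x\in Y$ be a non-hyperelliptic curve with Mumford--Tate group
$\operatorname{GSp}_{2g}$. This excludes countably many proper
subvarieties, and no proper weakly special subvariety of positive dimension
passes through the Jacobian of $x$. Let $Z$ be a smooth germ at $x$ of
positive dimension, and let $Z'$ be the Zariski closure of $\beta(Z)$. Take
for $W$ the closure of the product of $\pi^{-1}(Z')$, formed in the smooth
locus of $\pi$, with the Torelli locus. Then
$$
\dim W=\bigl(\dim Z'+\dim\CA_g-(d+1)\bigr)+d ,
$$
so Theorem \ref{AS} gives $\dim Z'\ge\dim Z+1$. Thus Lemma \ref{jets}
applies to $\beta$.

Next, let $P$ be the scheme of admissible tuples over $\Z[1/N]$, an open
subset of a vector bundle over $U$. The connection lifts the vector fields
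$\p/\p t_i$ to commuting derivations $D_i$ of $\CO_P$. For each $k\ge1$,
form the matrix
$$
\bigl(D^\alpha\beta^I\bigr)_{|\alpha|\le Ak,\ |I|\le k} .
$$
Let $\mathcal J\subset\CO_P$ be the ideal generated by those minors of
these matrices which use all of the rows $\alpha$, together with their
iterated derivatives. Suppose that $\mathcal J$ has a complex zero. Extend
this tuple horizontally over a ball. There all of the minors vanish
identically, contrary to Lemma \ref{jets}.

Hence the zero scheme of $\mathcal J$ lies over finitely many primes. Since
$P$ is noetherian, the matrices with $k\le k_0$ suffice to generate
$\mathcal J$, for some $k_0$. Let $p>Ak_0$ avoid this finite set of primes.

The given sections define a map $U'\to P$ which intertwines $\p/\p t_i$
with $D_i$, and pulls $\mathcal J$ back to the unit ideal. So for some
$k\le k_0$, one of the minors is not identically zero on $U'$. At a point
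$x$ where it is non-zero, polynomials in $\beta$ of degree at most $k$
realize all jets of order $Ak$.

In particular, they realize the leading term $(t_i-t_i(x))^j$ for each
$j\le Ak$. A product of at most $d(p/Ak+1)$ such polynomials has the
required leading term. Its degree is at most $dp/A+dk_0$, which is at most
$\eps p$ for large $p$.
\end{proof}

\section{The Hodge numbers of Galois subrepresentations}

If $S$ is a de Rham representation of $\Gal(\Qbar_p/\Q_p)$, write $h^j(S)$
for the dimension of $\gr^jD_{\mathrm{dR}}(S)$ over the field of
coefficients. In $H^d(\CM_g,\VV_\lambda)$, the largest possible index is
$j=w$; it corresponds to logarithmic forms of top degree.

\begin{theorem} \label{main}
Let $g\ge11$ and $\eps>0$. There is a constant $p_0=p_0(g,\eps)$ with the
following property. If $p\ge\max(p_0,w+2)$ is prime, and
$$
S\subset H^d(\CM_g\o\Qbar,\VV_\lambda\o\Qbar_p)
$$
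is any subspace stable under $\Gal(\Qbar_p/\Q_p)$, then
$$
h^{w-k}(S)\ge h^w(S) \quad\text{for all integers $k$ with }
\eps p\le k\le\lambda_g .
$$
\end{theorem}

\begin{remark}
The inequality comes from decomposing a holomorphic form modulo $p$ by
means of the isomorphism of Deligne and Illusie \cite{DI}. The ratios
$u_i/u_0$ which appear in the proof are a version of the obstruction of
Dwork and Ogus \cite{DO}, who showed that the canonical lifting of a
general Jacobian is not a Jacobian modulo $p^2$. We need more than the
non-vanishing of this obstruction, and this is the purpose of Proposition
\ref{socle}. The hypothesis $g\ge11$ is the inequality $c\ge d+2$.
\end{remark}

We first recall the integral $p$-adic Hodge theory that we need. Put
$n=|\lambda|$ and $m=\lambda_g$, and let
$$
V=(\Lambda^gH)^{\o m}\o H^{\o(n-gm)} .
$$
The corresponding local system $\VV$ contains $\VV_\lambda$ as a summand.
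Let $\hat U$ be the $p$-adic completion of $U$, with the lifting of
Frobenius $\sigma(t_i)=t_i^p$. On $\hat U$, the bundle $V$ carries a
horizontal $\sigma$-linear map $\Phi$, such that $\Phi_a=p^{-a}\Phi$ maps
$\Fil^aV$ into $V$. These maps are compatible with tensor products, and
\begin{equation} \label{pairing}
\pair{\Phi_ay}{\Phi_kv}=p^{n-a-k}\sigma\pair yv
\qquad(y\in\Fil^aV,\ v\in\Fil^kV) .
\end{equation}
Moreover, $\pair yv=0$ if $a+k>n$.

Let $M$ be the $d$th cohomology group of the logarithmic de Rham complex of
$V$ on $X\o\Z_p$, and let $\Fil^jM$ be that of the $j$th step of its Hodge
filtration. The following is due to Faltings \cite[Theorems 4.1, 5.3 and
6.2]{Faltings}; see also \cite{LYZ} for the logarithmic categories
involved.

\begin{theorem} \label{faltings}
Suppose that $w\le p-2$.
\begin{enumerate}
\item The groups $\Fil^jM$ inject into $M$. With the divided Frobenius maps
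$\varphi_j:\Fil^jM\to M$, it is a Fontaine--Laffaille module \cite{FL}; in
particular, $M=\sum_j\varphi_j(\Fil^jM)$.
\item After restriction to $\hat U$, the map $\varphi_j$ is induced by
$\Lambda^d(d\sigma/p)\o\Phi_{j-d}$, acting on $\Omega^d\o\Fil^{j-d}V$.
\item The representation $H^d(X^\circ\o\Qbar,\VV\o\Q_p)$ is crystalline,
with filtered $\varphi$-module $M\o\Q_p$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Pull $S$ back to $X^\circ$. It is defined over a finite extension of
$\Q_p$, and restriction of scalars multiplies all of the numbers $h^j(S)$
by the same integer. It also replaces $V$ by a sum of copies of $V$, to
which the argument below applies componentwise. So we may suppose that $S$
has coefficients in $\Q_p$.

Let $M_S$ be the preimage of $D_{\mathrm{cris}}(S)$ in $M$, with the
induced filtration. Then
\begin{equation} \label{strong}
M_S=\sum_j\varphi_j(\Fil^jM_S) .
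\end{equation}
Indeed, the torsion of $M$ is a Fontaine--Laffaille submodule, being the
kernel of a power of $p$. Modulo torsion, the right-hand side is a
sublattice of the left. Its index is $p^{t_N-t_H}$, where $t_N$ and $t_H$
are the Newton and Hodge numbers of $D_{\mathrm{cris}}(S)$, and these are
equal by weak admissibility.

The group $\Fil^wM_S$ is a saturated submodule of rank $h^w(S)$ of the free
module $\Fil^wM=H^0(X\o\Z_p,\Omega^d(\log D)\o\Fil^nV)$. By \eqref{strong},
we may write its elements as
$$
F=\sum_j\varphi_j(y_j), \qquad y_j\in\Fil^jM_S ,
$$
with $y_j$ depending linearly on $F$. Suppose that $h^{w-k}(S)<h^w(S)$.
Then there is an $F$, non-zero modulo $p$, such that the image of $y_{w-k}$
in $\gr^{w-k}M$ is torsion. We fix this $F$.

\begin{lemma} \label{exact}
Let $v$ be a section of $\Fil^kV$ on $\hat U$ such that
$\nabla v\in\Omega^1\o\Fil^kV$. Modulo $p$, the section $\Phi_kv$ is
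horizontal, and the form $\pair{F}{\Phi_kv}$ is exact.
\end{lemma}

\begin{proof}
The first assertion holds because $\nabla\Phi_kv=(d\sigma\o\Phi_k)\nabla v$,
and $p$ divides $d\sigma$.

The map $y\mapsto\pair yv$ on $\Omega^d\o\Fil^{n-k}V$ vanishes on
$\Omega^d\o\Fil^{n-k+1}V$. It also vanishes on $\nabla\zeta$ for
$\zeta\in\Omega^{d-1}\o\Fil^{n-k+1}V$, since $\pair\zeta v$ and
$\pair\zeta{\nabla v}$ are both zero. It therefore defines a linear map
$\gr^{w-k}M\to\Omega^d(\hat U)$. The target is torsion-free, so
$\pair{y_{w-k}}v=0$.

Represent each $y_j$ by a form on $\hat U$. For some $(d-1)$-form $\zeta$
with values in $V$,
$$
F=\sum_j\bigl(\Lambda^d(d\sigma/p)\o\Phi_{j-d}\bigr)y_j+\nabla\zeta .
$$
Pair this equation with $\Phi_kv$, and apply \eqref{pairing}. The terms
with $j<w-k$ are divisible by $p$, and those with $j\ge w-k$ vanish. Thus
$\pair F{\Phi_kv}\equiv d\pair\zeta{\Phi_kv}$ modulo $p$.
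\end{proof}

We now construct sections $v$ to which the lemma applies. Write
$\nabla e_a\equiv\sum_b\kappa_{ab}f_b$ modulo $E$. The symmetric matrices
$\nu$ satisfying $\sum\nu_{ab}\kappa_{ab}=0$ form a sheaf of rank at least
$c\ge d+2$. After shrinking $U$ and enlarging $N$, once and for all, we may
choose sections $\nu^1,\dots,\nu^{d+2}$ of this sheaf which are linearly
independent at every point.

Let $v_0=f_1\wedge\dots\wedge f_g$, and let $v_i$ be the image of $v_0$
under the derivation $f_a\mapsto\sum_b\nu^i_{ab}e_b$, $e_a\mapsto0$. Then
$v_i\in\Fil^1\Lambda^gH$, and
$$
\nabla v_i\equiv\Bigl(\sum\nu^i_{ab}\kappa_{ab}\Bigr)v_0=0 \pmod{\Fil^1} .
$$

From now on, we work on a component of $U\o\Fbar_p$ on which $F$ is
non-zero. As in Lemma \ref{exact}, the sections $s_0=\Phi_0v_0$ and
$s_i=\Phi_1v_i$ are horizontal. Put $u_i=\pair\ell{s_i}$. The function
$u_0$ is the determinant of the Hasse--Witt matrix $\pair{e_a}{\Phi_0f_b}$,
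so it is non-zero, the general curve being ordinary \cite{Koblitz}.

By \eqref{pairing} for $H$, the sections $\Phi_1e_a$ and $\Phi_0f_a$ form a
symplectic basis. The Lagrangian subspaces on which $\pair{\,\cdot\,}{s_0}$
does not vanish are spanned by the vectors
$\Phi_1e_a+\sum_b\tau_{ab}\Phi_0f_b$, with $\tau$ a symmetric matrix. In
this chart,
$$
\frac{\pair{\,\cdot\,}{s_i}}{\pair{\,\cdot\,}{s_0}}
=-\sum_{a,b}(\nu^i_{ab})^p\,\tau_{ab} \qquad(1\le i\le d+2) ,
$$
and these linear functions are independent, as $p$ is odd.

Thus $(s_0,\dots,s_{d+1})$ is admissible where $u_0\ne0$. By Proposition
\ref{socle}, the functions $u_1,\dots,u_{d+1}$ are not all zero; say
$u_1\ne0$. The same formula shows that $(s_1,\dots,s_{d+2})$ is admissible
where $u_0u_1\ne0$.

Write $F=\ell^{\o m}\o F'$, where $F'$ is a $d$-form with values in
$E^{\o(n-gm)}$. Since the Hasse--Witt matrix is generically invertible,
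there is a tensor product $v'$ of the basis vectors $f_a$ such that the
$d$-form $\theta=\pair{F'}{\Phi_0v'}$ is non-zero. As $k\le m$, we may
apply Lemma \ref{exact} to the sections
$$
v=v_0^{\o(m-k)}\o v_{i_1}\o\dots\o v_{i_k}\o v' ,
\qquad 1\le i_1,\dots,i_k\le d+2 .
$$
We find that the forms $u_0^{m-k}u_{i_1}\cdots u_{i_k}\theta$ are exact. In
other words,
\begin{equation} \label{forms}
u_0^{m-k}\,u_1^k\;Q(u_2/u_1,\dots,u_{d+2}/u_1)\;\theta
\end{equation}
is exact for every polynomial $Q$ of degree at most $k$.

Choose a general point $x$, at which $u_0$, $u_1$ and $\theta$ do not
vanish. As $k\ge\eps p$, we may take for $Q$ the polynomial given by
Proposition \ref{socle} for the tuple $(s_1,\dots,s_{d+2})$. The expansion
of \eqref{forms} at $x$ then has a non-zero coefficient of
$$
\prod_{i=1}^d\bigl(t_i-t_i(x)\bigr)^{p-1}\,dt_1\wedge\dots\wedge dt_d .
$$
In characteristic $p$, this coefficient vanishes for every exact form. This
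contradiction proves the theorem.
\end{proof}

\section{The simple summands of the cohomology of $\Mbar_{g,n}$}

We now transfer Theorem \ref{main} to the moduli spaces of stable curves.
Fix $g\ge11$ and $0<\delta<1/2g$. Let $w=d+n$, and let $p$ be a prime with
$w+2\le p\le2(w+2)$. We say that a representation $S$ \emph{has a gap} if
$h^{w-k}(S)=0$ for some integer $k$ with $\delta n\le k\le(1/g-\delta)n$.

\begin{theorem} \label{stable}
There is a constant $\eta>0$ such that the following holds for all large
$n$. For every decomposition of $H^w(\Mbar_{g,n}\o\Qbar,\Qbar_p)$ into a
direct sum of subrepresentations $S$ of $\Gal(\Qbar_p/\Q_p)$,
$$
\sum_{\text{$S$ has a gap}}h^w(S)<e^{-\eta n}\,h^{w,0}(\Mbar_{g,n}) .
$$
\end{theorem}

\begin{proof}
Each forgetful map $\Mbar_{g,i}\to\Mbar_{g,i-1}$ is a family of nodal
curves, whose relative dualizing sheaf has direct image $E$. Hence, with
$K$ denoting canonical bundles,
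$$
H^0(\Mbar_{g,n},K)=H^0(\Mbar_g,K\o E^{\o n})
=\bigoplus_{|\lambda|=n}H^0(\Mbar_g,K\o\mathbb S_\lambda E)^{\oplus f_\lambda} ,
$$
where $\mathbb S_\lambda$ is the Schur functor, and $f_\lambda$ is the
number of standard tableaux of shape $\lambda$.

Let $\mathcal C^n$ be the $n$th fibre power of the universal curve over
$\CM_g$. There is a Galois-equivariant map
$$
\iota:H^w(\Mbar_{g,n})\to H^w(\mathcal C^n)\to H^d(\CM_g,\HH^{\o n}) .
$$
The first arrow restricts to the preimage of $\CM_g$, and pushes forward
along the proper birational map to $\mathcal C^n$. The second is the
relative K\"unneth projector defined by the canonical class of the fibres.
On $\gr^w$ of de Rham cohomology, $\iota$ sends a holomorphic form to the
corresponding section of $K\o E^{\o n}$, so it is injective there.

The local system $\HH^{\o n}$ is the sum of $f_\lambda$ copies of each
$\VV_\lambda$ with $|\lambda|=n$, and of Tate twists of smaller local
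systems, which do not contribute to $\gr^w$. Suppose that $S$ has a gap.
Then so does its image in any copy of $H^d(\CM_g,\VV_\lambda)$. If
$\lambda_g\ge(1/g-\delta)n$, Theorem \ref{main} with $\eps=\delta/3$ shows
that this image has $h^w=0$. By \eqref{betti} and the injectivity of
$\iota$ on $\gr^w$,
$$
\sum_{\text{$S$ has a gap}}h^w(S)\le
C_g\sum_{\lambda_g<(1/g-\delta)n}f_\lambda\dim\VV_\lambda .
$$

Both $\dim\VV_\lambda$ and the number of terms are bounded by polynomials
in $n$. By Frobenius's formula, $f_\lambda$ agrees with the multinomial
coefficient $n!/\lambda_1!\cdots\lambda_g!$ up to polynomial factors. Since
$\lambda/n$ stays away from $(1/g,\dots,1/g)$, the right-hand side is
$O(b^n)$ for some $b<g$.

Finally, write $n=gq+r$ with $0\le r<g$, and let $\lambda$ have $r$ parts
equal to $q+1$ and $g-r$ parts equal to $q$. Then
$\mathbb S_\lambda E=(\det E)^q\o\Lambda^rE$. Since $\det E$ is big,
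$K\o\mathbb S_\lambda E$ has a non-zero section for large $n$. Therefore
$h^{w,0}(\Mbar_{g,n})\ge f_\lambda\ge g^nn^{-C}$ for some constant $C$.
\end{proof}

The theorem of the introduction follows. We take motives in the sense of
Andr\'e \cite{Andre}, over $\Q$ and with coefficients in $\Qbar$. Their
category is semisimple, and $H^w(\Mbar_{g,n})$ belongs to it, as a summand
of the cohomology of a smooth projective cover. A decomposition into simple
motives induces a decomposition of the $p$-adic realization for every $p$.
Motivated correspondences are compatible with the de Rham comparison
isomorphism, so $h^j(S)=h^{j,w-j}(S)$ for each summand, and Theorem
\ref{stable} applies.

\begin{remark}
Theorem \ref{main} concerns subrepresentations. To draw the same conclusion
for the irreducible subquotients of the global Galois representation, one
would need the semisimplicity conjecture. Also, we have not excluded that
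the simple summands are tensor constructions on smaller motives.
\end{remark}

\end{document}
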